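\documentclass{amsproc}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[textwidth=15cm, textheight=21cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dy}[2]{\lfloor #1\rfloor_{#2}}
\newcommand{\dimL}{\underline{\dim}_{A}\,}
\newcommand{\dimqL}{\underline{\dim}_{qA}\,}
\newcommand{\dimloc}{\underline{\dim}_{\mathrm{loc}}\,}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Lower Assouad dimension with overlaps]{The Lower Assouad Dimension of Self-Similar Measures with Overlaps}
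\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hare and Troscheit showed that the lower Assouad dimension of a self-similar measure of finite type on the line is the infimum of its lower local dimensions, and asked whether finite type is needed. We prove the equality for all self-similar and self-conformal measures on $\R^d$.

We then find the common value for every self-similar measure on the line whose contraction ratios $r_i$ are either, up to sign, powers of one number, or are all algebraic. The translations and the probabilities $p_i$ are arbitrary and no separation is assumed. If there are no exact overlaps, the value is $\min\{1,\min_i\log p_i/\log|r_i|\}$. For the same systems we determine the $L^q$-spectrum for all $q>1$ and the dimension of the projection of every ergodic measure. In particular, every Bernoulli convolution with a transcendental parameter in $(1/2,1)$ has lower Assouad dimension one and Frostman dimension one.
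\end{abstract}

\maketitle

\section{Introduction}

The lower Assouad dimension of a measure, also called its lower regularity dimension \cite{KLV}, is the slowest rate at which the mass of a ball can decay, over all centres in the support and all pairs of scales. It is at most the lower local dimension at any point of the support, and in general it can be strictly smaller than the infimum of these. Hare and Troscheit \cite[Theorem 4.7]{HT} proved that it equals this infimum for self-similar measures of finite type on $\R$, and asked in \cite[Remark 4.8]{HT} whether the same is true of all self-similar measures.

Behind that question lies the problem of evaluating these numbers when the pieces of the measure overlap. For the Hausdorff dimension this is the exact overlaps conjecture. After work of Hochman \cite{Ho}, Varj\'u \cite{V2}, Rapaport \cite{Ra} and others, it was recently proved on the line by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK}. Those theorems describe almost every point. The local dimension at the worst point is governed instead by the $L^q$-spectrum for large $q$. This spectrum is understood under the weak separation condition \cite{LN} and, by a theorem of Shmerkin \cite{Sh}, under exponential separation. However, exponential separation can fail for equicontractive systems without exact overlaps \cite{Ba,BK}, and it is not known for all transcendental Bernoulli convolutions.

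In this paper we answer the question of Hare and Troscheit and then evaluate the dimension with no separation hypothesis. Notation is collected in Section \ref{Def}. In Section \ref{loc} we show, by a short and elementary argument, that the lower Assouad dimension of any self-similar or self-conformal measure on $\R^d$ equals its minimal local dimension.

Our main result, Theorem \ref{main}, is proved in Section \ref{Lq}. It concerns self-similar measures $\mu$ given by maps $S_i(x)=r_ix+d_i$ and probabilities $p_i$, where either the $|r_i|$ are integer powers of one number or the $r_i$ are algebraic. This includes all equicontractive measures and all measures of finite type. We prove that
\begin{equation}\label{intro}
\dimL\mu=\min\Big\{1,\ \inf_g\frac{\log P(g)}{\log|r_g|}\Big\},
\end{equation}
where $g$ runs over the compositions of the $S_i$, $r_g$ is the ratio of $g$, and $P(g)$ is the total probability of the words representing $g$. We also obtain the analogous formula for the $L^q$-spectrum, for all $q>1$. Thus, for these systems, exact overlaps are the only cause of a drop in any of these dimensions. It follows that every Bernoulli convolution with a transcendental parameter in $(1/2,1)$ satisfies $\mu(B(x,r))\le C_\varepsilon r^{1-\varepsilon}$ for all $x$, $r$ and $\varepsilon>0$. This strengthens Varj\'u's theorem \cite{V2}. Shmerkin \cite{Sh} had obtained the bound outside a set of parameters of Hausdorff dimension zero. We do not prove \eqref{intro} for arbitrary contraction ratios; see Remark \ref{open}.

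The main result is deduced, through a variational principle, from a dimension formula for projections of arbitrary ergodic measures, which is proved in Section \ref{erg}. Under exponential separation that formula is due to Jordan and Rapaport \cite{JR}, who argued in the opposite direction, starting from Shmerkin's theorem. For Bernoulli measures it is the theorem of \cite{OA,KK}. The proofs there add up the contributions of many independent blocks of digits, and such blocks are not available for a general ergodic measure. We use a single block and the chain rule for mutual information. The two estimates that make this possible are established in Section \ref{fine}.

\section{Definitions and basic properties}\label{Def}

\subsection{Dimensions of measures}

Measures on $\R^d$ are compactly supported Borel probability measures, balls are closed, and logarithms are to base $2$.

\begin{definition}
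The \textbf{lower Assouad dimension} $\dimL\mu$ is the supremum of those $t$ for which there are $c_1,c_2>0$ such that
\[
\frac{\mu(B(x,R))}{\mu(B(x,r))}\ge c_2\Big(\frac Rr\Big)^t\quad\text{for all }x\in\supp\mu\text{ and }0<r\le R\le c_1 .
\]
The \textbf{quasi-lower Assouad dimension} $\dimqL\mu$ is obtained by requiring this only for $r\le R^{1+\delta}$ and then letting $\delta\downarrow0$.
\end{definition}

The lower local dimension is $\dimloc\mu(x)=\liminf_{r\to0}\log\mu(B(x,r))/\log r$. By \cite[Proposition 2.3]{HT},
\begin{equation}\label{chain}
\dimL\mu\le\dimqL\mu\le\inf_{x\in\supp\mu}\dimloc\mu(x).
\end{equation}
Put $Q(r)=\sup\{\mu(E):\diam E\le r\}$. The \textbf{Frostman dimension} of $\mu$ is
\[
\dim_\infty\mu=\liminf_{r\to0}\frac{\log Q(r)}{\log r}.
\]
It is a lower bound for every lower local dimension.

Let $\mathcal D_s$ be the family of half-open dyadic intervals of length $2^{-s}$. For a measure $\mu$ on $\R$ and $q>1$, the \textbf{$L^q$-spectrum} is
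\[
\tau(q)=\liminf_{s\to\infty}-\frac1s\log\sum_{J\in\mathcal D_s}\mu(J)^q .
\]
H\"older's inequality gives $\tau(q)\le q-1$. The sum lies between $\max_J\mu(J)^q$ and $\max_J\mu(J)^{q-1}$, so
\begin{equation}\label{qinfty}
\dim_\infty\mu=\lim_{q\to\infty}\tau(q)/q .
\end{equation}

\subsection{Self-similar measures}

Let $\Phi=\{S_i\}_{i\in\Lambda}$ be a finite iterated function system (IFS) whose attractor $K$ is not a singleton. For a word $w=i_1\dots i_n$ we write $S_w=S_{i_1}\circ\dots\circ S_{i_n}$, $K_w=S_w(K)$ and $w^-=i_1\dots i_{n-1}$, and we let $[w]\subseteq\Lambda^{\N}$ be the corresponding cylinder. The shift on $\Lambda^\N$ is $\sigma$, the first $n$ letters of $\omega$ form the word $\omega|_n$, and $\pi(\omega)$ is the unique point of $\bigcap_nK_{\omega|_n}$. If the $S_i$ are similarities and $(p_i)$ is a positive probability vector, the associated \textbf{self-similar measure} is the image under $\pi$ of the Bernoulli measure giving $[w]$ the mass $p_w=p_{i_1}\cdots p_{i_n}$.

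Except in Section \ref{loc}, we take $S_i(x)=r_ix+d_i$ on $\R$ with $0<|r_i|<1$. We write $r_w=r_{i_1}\cdots r_{i_n}$, and $r_{\min}$, $r_{\max}$ for the least and greatest of the $|r_i|$. The IFS has \textbf{no exact overlaps} if distinct words give distinct maps.

\begin{definition}
The IFS has \textbf{small sumsets} if there is $C_0>0$ such that, for all $n,M\ge1$,
\[
\#\{S_{w_1}(0)+\dots+S_{w_M}(0):w_1,\dots,w_M\in\Lambda^n\}\le(M+1)^{C_0n}.
\]
\end{definition}

\begin{lemma}\label{sumsets}
The IFS has small sumsets, whatever the translations $d_i$, in each of the following cases:

(i) the $|r_i|$ are integer powers of one number $\lambda\in(0,1)$;

(ii) the $r_i$ are algebraic.
\end{lemma}

\begin{proof}
For $w=i_1\dots i_n$ we have $S_w(0)=\sum_{j=1}^nr_{i_1}\cdots r_{i_{j-1}}d_{i_j}$.

(i) Let $r_{\min}=\lambda^k$. Then $S_w(0)$ is a combination of the numbers $\lambda^ld_i$, $0\le l<kn$, $i\in\Lambda$, with coefficients in $\{-1,0,1\}$. Hence there are at most $(2M+1)^{kn\#\Lambda}$ sums.

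(ii) Fix a basis of the number field generated by the $r_i$, and let $k$ be its degree. Multiplication by $r_i$ is given by a rational matrix; let $b$ be a common denominator of all the entries. Then $S_w(0)=b^{-n}\sum_iz_id_i$, where each $z_i$ has integer coordinates of modulus at most $B^n$, for a constant $B$. Hence there are at most $(2MB^n+1)^{k\#\Lambda}$ sums.
\end{proof}

Systems of finite type in the sense of \cite{HT} satisfy (i). Indeed, for each letter $i$, two different words of the form $i\dots i$ have the same neighbourhood type, and this makes $\log|r_i|/\log r_{\min}$ rational.

\subsection{Entropy}

For a real random variable $X$ and $s\in\Z$ put $\dy Xs=\lfloor2^sX\rfloor$. We write $H$ for Shannon entropy, $H_E$ for entropy with respect to $\PP(\,\cdot\mid E)$, and $I(A;V)=H(A)-H(A\mid V)$ for mutual information. The total variation distance is $\|\theta-\theta'\|=\sup_B|\theta(B)-\theta'(B)|$. Besides the chain rule we use the following standard facts, in which $A$ and $A'$ take finitely many values.

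\begin{itemize}
\item[(E1)] $H(A\mid V)$ is a concave function of the joint law of $(A,V)$. For a mixture of two laws it exceeds the corresponding average by at most $1$.
\item[(E2)] If $V$ confines $A$ to at most $k(V)$ values, then $H(A\mid V)\le\E\log k(V)$. Also $H(A\mid V)\le H(A'\mid V)+H(A\mid A',V)$ and $I(A;V)\le I(A';V)+H(A\mid A')$.
\item[(E3)] If $A'$ is a function of $A$, then $I(A;V\mid A')=I(A;V)-I(A';V)$.
\item[(E4)] (Pinsker) If $\nu$ is the law of $V$ and $\nu_a$ is its law given $A=a$, then $\E\|\nu_A-\nu\|\le\sqrt{I(A;V)}$.
\item[(E5)] (Gibbs) $H(A)\le-\E\log\varphi(A)+\log\sum_a\varphi(a)$ for every positive function $\varphi$.
\item[(E6)] If $A$ ranges over a fixed finite set and $V$ over a fixed compact interval, then $H(A\mid V)$ is a weakly upper semicontinuous function of the joint law. Indeed, it is the infimum of $-\E\log\varphi(A,V)$ over positive continuous $\varphi$ with $\sum_a\varphi(a,\cdot)=1$.
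\end{itemize}

\section{The lower Assouad dimension and the minimal local dimension}\label{loc}

In this section $K\subset\R^d$, the maps $S_i:K\to K$ are injective contractions, and $\mu=m\circ\pi^{-1}$ for a probability measure $m$ on $\Lambda^\N$. We normalize so that $\diam K=1$, and assume that there is $D\ge1$ with
\begin{equation}\label{bd}
|S_w(x)-S_w(y)|\ge D^{-1}\diam(K_w)\,|x-y|\quad\text{and}\quad0<m[vw]\le D\,m[v]\,m[w]
\end{equation}
for all $x,y\in K$ and all words $v,w$. Then $\supp\mu=K$. Every self-similar measure satisfies \eqref{bd}. By bounded distortion, so does the projection of every fully supported quasi-Bernoulli measure to a $C^{1+\varepsilon}$ self-conformal set.

The following lemma uses the same decomposition as the submultiplicativity argument of Peres and Solomyak \cite{PS}.

\begin{lemma}\label{ratio}
There is $C\ge2$ such that $\mu(B(x,r))\le C\,Q(Cr/R)\,\mu(B(x,R))$ for all $x\in K$ and $0<r\le R\le1$.
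\end{lemma}

\begin{proof}
If $r>R/2$ then $Q(Cr/R)=1$, so assume $r\le R/2$. The cylinders of the words $w$ with $\diam K_w\le R/2<\diam K_{w^-}$ partition $\Lambda^\N$. By \eqref{bd} these words satisfy $\diam K_w\ge cR$, where $c=\min_i\diam K_i/(2D)$, and therefore $\diam S_w^{-1}(B(x,r))\le2Dr/(cR)$. Let $\mathcal W$ consist of those for which $K_w$ meets $B(x,r)$. The second inequality in \eqref{bd} extends from cylinders $[w]$ to Borel sets, so
\[
\mu(B(x,r))\le D\sum_{w\in\mathcal W}m[w]\,\mu\big(S_w^{-1}(B(x,r))\big)\le D\,Q\Big(\frac{2Dr}{cR}\Big)\sum_{w\in\mathcal W}m[w].
\]
As $K_w\subseteq B(x,R)$ for $w\in\mathcal W$, the last sum is at most $\mu(B(x,R))$.
\end{proof}

\begin{theorem}\label{local}
Assume \eqref{bd}; for example, let $\mu$ be any self-similar measure on $\R^d$. Then
\[
\dimL\mu=\dimqL\mu=\min_{x\in\supp\mu}\dimloc\mu(x)=\dim_\infty\mu .
\]
Moreover, there are $x_0\in K$ and $c>0$ such that $\mu(B(x_0,r))\ge c\,r^{\dim_\infty\mu}$ for all $0<r\le1$. In particular, the minimum is attained at a point where the local dimension exists.
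\end{theorem}

\begin{proof}
Write $a=\dim_\infty\mu$. If $0\le t<a$, then $Q(r)\le C_tr^t$ for all $r>0$, and Lemma \ref{ratio} gives $\dimL\mu\ge t$. Thus $\dimL\mu\ge a$. In view of \eqref{chain}, it remains to find $x_0$.

Suppose there is no such point, and let $C$ be as in Lemma \ref{ratio}. For every $x\in K$ there is then a radius $R_x\le1/2$ with $\mu(B(x,2R_x))\le(2C)^{-1}(R_x/C)^a$. Finitely many of the balls $B(x,R_x)$ cover $K$; call them $B(x_j,R_j)$. Put $\rho_j=R_j/C$ and $R_0=\min_jR_j$. If $y\in K\cap B(x_j,R_j)$ and $r\le R_0$, then
\[
\mu(B(y,r))\le C\,Q(r/\rho_j)\,\mu(B(y,R_j))\le\tfrac12\rho_j^a\,Q(r/\rho_j).
\]
Choose $\varepsilon>0$ with $\rho_j^\varepsilon\ge1/2$ for all $j$, and let $F(r)=Q(r)r^{-a-\varepsilon}$. Since $Q(r)\le\sup_{y\in K}\mu(B(y,r))$, we have $F(r)\le\max_jF(r/\rho_j)$ for $r\le R_0$. As $F\le R_0^{-a-\varepsilon}$ on $(R_0,\infty)$ and $\rho_j\le1/4$, iteration shows that $F$ is bounded. Hence $\dim_\infty\mu\ge a+\varepsilon$, a contradiction.
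\end{proof}

\begin{remark}
For self-conformal measures, the link between $\dim_\infty\mu$ and the least local dimension belongs to the multifractal theory developed by Feng \cite{Fe}. The point of Theorem \ref{local} is the equality with the lower Assouad dimension.
\end{remark}

\section{Entropy at fine scales}\label{fine}

The two lemmas of this section concern general real random variables.

\subsection{Locating the entropy of a variable with small sums}

For a finitely valued random variable $Y$ put
\[
v_s(Y)=4^s\,\E\Var(Y\mid\dy Ys)\in[0,1/4].
\]
The idea that a bound on sums of independent copies converts entropy at arbitrarily fine scales into local variance is the key step of \cite[Lemma 3.2]{OA} and \cite[Theorem 1.3]{KK}. Those results bound a sum over all scales from below. We need many individual scales at which the variance exceeds a fixed threshold. We obtain them from the Berry--Esseen theorem, which was applied to repeated convolutions in a similar way by Hochman \cite{Ho}. Averaging entropy over translated grids is a device of Wang and Varj\'u; see \cite{V1}.

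\begin{lemma}\label{sparse}
For every $\gamma>0$ there is $\varepsilon\in(0,1)$ with the following property. Let $Y$ be finitely valued, and suppose that for some $m>0$ and all $M\ge1$ the sum of $M$ independent copies of $Y$ has entropy at most $m\log(M+1)$. Then for every integer $N\ge0$ there is $u\in[0,1]$ such that
\[
\#\{s\ge N:v_s(Y+u)\ge\varepsilon\}\ge\varepsilon\big(H(Y\mid\dy YN)-\gamma m-2\big).
\]
\end{lemma}

\begin{proof}
For $s\in\Z$ define
\[
\bar v_s=\int_0^1v_s(Y+2^{-s}u)\,du,\qquad\bar H_s(Y)=\int_0^1H(\dy{Y+2^{-s}u}s)\,du,
\]
and $e_s(Y)=\bar H_{s+1}(Y)-\bar H_s(Y)$. Let $\theta$ be the law of $Y$, and put
\[
g_s(z)=\min\big\{\theta[z-2^{-s-1},z),\ \theta[z,z+2^{-s-1})\big\},\qquad b_s(Y)=2^s\int_\R g_s(z)\,dz .
\]
Note that $b_s$ is a concave function of $\theta$.

\emph{Step 1: comparison of $e_s$, $b_s$ and $\bar v_s$.} Let $J_z=[z-2^{-s-1},z+2^{-s-1})$ and let $\mathsf h$ be the binary entropy function. The number $e_s(Y)$ is the average, over translated grids of mesh $2^{-s}$, of the entropy gained by halving the cells. Thus
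\[
e_s(Y)=2^s\int_\R\theta(J_z)\,\mathsf h\big(g_s(z)/\theta(J_z)\big)\,dz,\qquad\text{where}\quad2^s\int_\R\theta(J_z)\,dz=1 .
\]
Since $2x\le\mathsf h(x)\le2\sqrt x$ on $[0,1/2]$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eb}
2b_s(Y)\le e_s(Y)\le\min\big\{1,2\sqrt{b_s(Y)}\big\}.
\end{equation}
Let $J$ be a half-open interval of length $2^{-s}$, with middle half $J'$. For any $c\in\R$,
\[
\int_J|y-c|\,d\theta(y)=\int_{-\infty}^c\theta(J\cap(-\infty,z))\,dz+\int_c^\infty\theta(J\cap[z,\infty))\,dz\ge\int_{J'}g_{s+1}(z)\,dz .
\]
Take $c$ to be the conditional mean of $Y$ on $J$, sum over the cells $J$ of a translated grid, and average over the translation. Each $z$ lies in a middle half for half of the translations. By Cauchy--Schwarz we get $2^{-s}\sqrt{\bar v_s}\ge\frac12\int g_{s+1}$, that is, $b_{s+1}(Y)\le4\sqrt{\bar v_s}$. Hence
\begin{equation}\label{ev}
e_{s+1}(Y)\le\min\{1,4\bar v_s^{1/4}\}.
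\end{equation}

\emph{Step 2: counting scales.} We claim that for every integer $j\ge0$,
\begin{equation}\label{count}
\#\{s:\bar v_s\ge2^{-j}\}\le32(j+12)m .
\end{equation}
Let $\Sigma$ be the sum of $M=2^{j+11}$ independent copies $Y_1,\dots,Y_M$ of $Y$. Suppose $\bar v_s\ge2^{-j}$, put $t=2^{-s}$, and choose $u$ with $v_s(Y+u)\ge2^{-j}$. Condition on all the labels $\dy{Y_i+u}s$. The $Y_i$ remain independent, and each is within $t$ of its conditional mean. Let $\rho^2$ be the conditional variance of $\Sigma$. As a function of the labels, $\rho^2/t^2$ is a sum of independent variables in $[0,1]$, and its mean is at least $2^{11}$. Its variance is at most its mean, so by Chebyshev's inequality $\rho\ge32t$ with probability at least $1/2$.

Fix labels with $\rho\ge32t$. We use the Berry--Esseen theorem for independent summands, which holds with constant $1$ \cite{vB}. It shows that the conditional distribution function of $\Sigma$ is uniformly within $t/\rho$ of the normal one with the same mean and variance. Within distance $\rho$ of the mean, the normal density exceeds $0.24/\rho$. So each interval of length $16t$ in this range has conditional probability at least $(16\cdot0.24-2)t/\rho\ge t/\rho$. For the conditional law of $\Sigma$ we therefore have $g_{s-5}\ge t/\rho$ on an interval of length $\rho$, and $b_{s-5}\ge1/32$.

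By concavity $b_{s-5}(\Sigma)\ge1/64$, and so $e_{s-5}(\Sigma)\ge1/32$ by \eqref{eb}. Since $\sum_se_s(\Sigma)\le H(\Sigma)\le(j+12)m$, this proves \eqref{count}.

\emph{Step 3: conclusion.} Choose $j_0\ge0$ such that $128\sum_{j\ge j_0}(j+13)2^{-j/4}\le\gamma$, and let $\mathcal S=\{s\ge N:\bar v_s\ge2^{-j_0}\}$. We have $\bar H_{N+1}(Y)\le H(\dy YN)+2$, and $\bar H_s(Y)\to H(Y)$ as $s\to\infty$. Group the scales outside $\mathcal S$ according to the $j$ for which $2^{-j-1}\le\bar v_s<2^{-j}$. Then \eqref{ev} and \eqref{count} give
\[
H(Y\mid\dy YN)-2\le\sum_{s\ge N}e_{s+1}(Y)\le\#\mathcal S+\gamma m .
\]
Put $\varepsilon=2^{-j_0-1}$. For $s\in\mathcal S$, periodicity gives $\int_0^1v_s(Y+u)\,du=\bar v_s\ge2\varepsilon$. Hence $v_s(Y+u)\ge\varepsilon$ on a set of $u\in[0,1]$ of measure at least $\varepsilon$. Some $u$ belongs to at least $\varepsilon\#\mathcal S$ of these sets.
\end{proof}

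\subsection{Approximate independence and saturation}

If a non-constant variable $Y$ is nearly independent of both $X$ and $X-Y$, then the law of $X$ is nearly invariant under a translation. It is then nearly uniform on a long range of scales. This last implication is also used in the non-saturation lemma of \cite{OA}.

\begin{lemma}\label{saturate}
For every $\varepsilon>0$ and $L\in\N$ there are $k\in\N$ and $\delta>0$ with the following property. Let $X,Y$ be bounded random variables and $s\in\Z$. Suppose that $\dy Ys$ is constant, that $4^s\Var Y\ge\varepsilon$, and that
\[
I(\dy Y{s+k};X)+I(\dy Y{s+k};X-Y)\le\delta .
\]
Then $H(\dy Xs\mid\dy X{s-L})\ge L-5$.
\end{lemma}

\begin{proof}
By rescaling we may take $s=0$. Put $t_0=\sqrt\varepsilon/2$ and choose an integer $M\ge L2^{L+1}/t_0$. Choose $k$ so large that $\zeta=2^{-k}$ satisfies
\[
\zeta<1/2,\qquad(t_0+\zeta)^2+2\zeta<\varepsilon,\qquad6M\zeta/t_0\le1/L,
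\]
and put $\delta=\zeta^4$.

Let $\tilde Y=2^{-k}\dy Yk$. Let $\nu,\xi$ be the laws of $X$ and $X-Y$, and let $\nu_y,\xi_y$ be their laws given $\tilde Y=y$. Call a value $y$ \emph{good} if $\|\nu_y-\nu\|\le\zeta$ and $\|\xi_y-\xi\|\le\zeta$. By (E4) and Markov's inequality, $\tilde Y$ is good with probability at least $1-2\zeta$. Let $y_0$ and $y_0+t$ be the least and greatest good values. Then $t<1$ and
\[
\varepsilon\le\E(Y-y_0)^2\le(t+\zeta)^2+2\zeta,
\]
so $t\ge t_0$.

Write $U_a$ for the uniform law on $[0,a]$, and $\theta^y$ for the translate of a law $\theta$ by $y$. Put $\|\theta-\theta'\|_t=\|\theta*U_t-\theta'*U_t\|$. This pseudometric is translation invariant and is at most $\|\theta-\theta'\|$. It is at most $\zeta/t$ if $\theta,\theta'$ are the laws of variables differing by at most $\zeta$. Hence, for good $y$,
\[
\|\nu-\xi^y\|_t\le\|\nu-\nu_y\|+\|\nu_y-(\xi_y)^y\|_t+\|\xi_y-\xi\|\le3\zeta/t .
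\]
Using this for $y_0$ and $y_0+t$ gives $\|\nu-\nu^t\|_t\le6\zeta/t$. Now $\nu*U_{Mt}$ is the average of the laws $\nu^{jt}*U_t$, $0\le j<M$, and so
\begin{equation}\label{tv}
\|\nu*U_t-\nu*U_{Mt}\|\le6M\zeta/t\le1/L .
\end{equation}

For a variable $V$ with law $\theta$, let $\mathcal H(\theta)=H(\dy V0\mid\dy V{-L})\in[0,L]$. Any translate of $U_{Mt}$ gives mass at least $1-2^{L+1}/(Mt)\ge1-1/L$ to the dyadic intervals of length $2^L$ contained in its support, so it has $\mathcal H\ge L-1$. By concavity, $\mathcal H(\nu*U_{Mt})\ge L-1$. The two laws in \eqref{tv} can be written as $(1-\frac1L)\theta_0+\frac1L\theta_1$ and $(1-\frac1L)\theta_0+\frac1L\theta_2$. By (E1) their values of $\mathcal H$ differ by at most $2$, and thus $\mathcal H(\nu*U_t)\ge L-3$. Finally, adding to $X$ a variable with values in $[0,1]$ changes each of $H(\dy X0)$ and $H(\dy X{-L})$ by at most $1$. Hence $\mathcal H(\nu)\ge L-5$.
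\end{proof}

\section{The dimension of projected ergodic measures}\label{erg}

Let $\Phi$ be an IFS of similarities of $\R$ and let $\eta$ be a $\sigma$-invariant probability measure on $\Lambda^\N$. We regard $\omega$ as a random sequence with law $\eta$ and put $X=\pi(\omega)$. Define $\chi(\eta)=-\E\log|r_{\omega_1}|$ and
\[
h(\eta)=\lim_n\frac{H(\omega|_n)}n,\qquad h_\Phi(\eta)=\lim_n\frac{H(S_{\omega|_n})}n,\qquad f(\eta)=\lim_n\frac{H(\omega|_n\mid X)}n .
\]
The three numerators are subadditive in $n$. For the last one this is because $X$ and $\omega|_n$ determine $X\circ\sigma^n$. So the limits exist and are infima. We omit $\eta$ from the notation when it is fixed.

Suppose that $\eta$ is ergodic. By a theorem of Feng and Hu \cite[Theorem 2.8]{FH}, the local dimension of $\pi\eta=\eta\circ\pi^{-1}$ exists and equals a constant $\alpha=\dim\pi\eta\le1$ at $\pi\eta$-almost every point. Consequently $H(\dy Xs)/s\to\alpha$ as $s\to\infty$; see \cite{FLR}.

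\begin{theorem}\label{ergodic}
If $\Phi$ has small sumsets, then for every ergodic measure $\eta$,
\[
\dim\pi\eta=\min\Big\{1,\frac{h_\Phi(\eta)}{\chi(\eta)}\Big\}.
\]
\end{theorem}

The proof has three parts. We first show that the fine digits of $S_{\omega|_n}(0)$ carry little information about $X$ or about $X-S_{\omega|_n}(0)$. We then show that, if $\alpha<1$, conditioning on an event of fixed probability cannot make $X$ nearly uniform on a long range of scales. These two lemmas hold for every $\Phi$. Finally we combine them with Section \ref{fine}. Part (i) of the first lemma is a form of the dimension formula of \cite{FH}.

\begin{lemma}\label{info}
Let $\eta$ be ergodic, and put $Y_n=S_{\omega|_n}(0)$ and $N=\lceil n\chi\rceil$. Then:

(i) $\alpha\chi=h-f$;

(ii) $\sup_{s\ge0}H(\dy X{s+L}\mid\dy Xs)\le\alpha L+o(L)$ as $L\to\infty$;

(iii) $H(Y_n\mid\dy{Y_n}N)=(h_\Phi-\alpha\chi)n+o(n)$;

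(iv) $I(Y_n;X\mid\dy{Y_n}N)+I(Y_n;X-Y_n\mid\dy{Y_n}N)=o(n)$.
\end{lemma}

\begin{proof}
Write $w=\omega|_n$ and $X'=X\circ\sigma^n$, so that $X=Y_n+r_wX'$. Let $\Delta=\big|N+\log|r_w|\big|$. We have
\begin{equation}\label{three}
\E\Delta=o(n),\qquad H(r_w)=O(\log n),\qquad I(w;X')=o(n).
\end{equation}
The first is the mean ergodic theorem. The second holds because $r_w$ takes at most $(n+1)^{\#\Lambda}$ values. The third follows from $I(w;X')\le I(w;\sigma^n\omega)=H(w)-nh$.

Given $w$, each of $\dy X{s+N}$ and $\dy{X'}s$ confines the other to at most $2^{\Delta+2}$ values. By (E2), \eqref{three} and stationarity,
\[
H(\dy X{s+N}\mid w)=H(\dy{X'}s\mid w)+o(n)=H(\dy Xs)+o(n),
\]
uniformly in $s\ge0$. Therefore, again uniformly in $s\ge0$,
\begin{equation}\label{window}
I(w;\dy X{s+N})=H(\dy X{s+N})-H(\dy Xs)+o(n).
\end{equation}
For fixed $n$ the left side increases to $I(w;X)$ as $s\to\infty$. Taking Ces\`aro means over $s=0,N,2N,\dots$ gives
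\begin{equation}\label{IwX}
I(w;X)=\alpha N+o(n),
\end{equation}
which is (i). By \eqref{window} and \eqref{IwX}, $H(\dy X{s+N}\mid\dy Xs)\le\alpha N+o(n)$ for all $s\ge0$. Taking the least $n$ with $N\ge L$ gives (ii).

Since $X'$ is bounded, given $r_w$ each of $\dy XN$ and $\dy{Y_n}N$ confines the other to $O(2^\Delta)$ values. By \eqref{three}, each has entropy $o(n)$ given the other. Hence
\begin{equation}\label{coarse}
H(\dy{Y_n}N)=\alpha N+o(n)\quad\text{and}\quad I(\dy{Y_n}N;X)=\alpha N+o(n).
\end{equation}
The map $S_w$ carries the same information as the pair $(Y_n,r_w)$, so $H(Y_n)=nh_\Phi+o(n)$, and (iii) follows. By (E3), the first term in (iv) is at most $I(w;X)-I(\dy{Y_n}N;X)$, which is $o(n)$ by \eqref{IwX} and \eqref{coarse}. The second term is at most $I(w;r_wX')\le I(w;X')+H(r_w)=o(n)$.
\end{proof}

\begin{lemma}\label{nonsat}
Let $\eta$ be ergodic. As $L\to\infty$, uniformly over integers $s\ge0$ and events $E$ of positive probability,
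\[
\PP(E)\,H_E(\dy X{s+L}\mid\dy Xs)\le\PP(E)\,\alpha L+o(L).
\]
\end{lemma}

\begin{proof}
It is enough to prove the reverse inequality
\begin{equation}\label{lower}
\PP(E)\,H_E(\dy X{s+L}\mid\dy Xs)\ge\PP(E)\,\alpha L-o(L)
\end{equation}
with the same uniformity. Indeed, by (E1) and Lemma \ref{info}(ii), the left sides for $E$ and for its complement add up to at most $\alpha L+o(L)$, and we may apply \eqref{lower} to the complement.

Extend $\omega$ to a two-sided stationary sequence, and let $\mathcal F_k$ be generated by the $\omega_j$ with $j\le k$. Let $\iota_L^0$ and $\iota_L$ be the values at $a=\dy XL$ of $-\log\PP(\dy XL=a)$ and $-\log\PP(\dy XL=a\mid\mathcal F_0)$, respectively. We first show that
\begin{equation}\label{iota}
\E(\alpha L-\iota_L)^+=o(L).
\end{equation}
The dyadic interval of length $2^{-L}$ containing $X$ lies in $B(X,2^{-L})$, so $\liminf_L\iota_L^0/L\ge\alpha$ almost surely. Bounded convergence gives $\E(\alpha L-\iota_L^0)^+=o(L)$. Next, $\E(\iota_L-\iota_L^0)^+\le\E\,2^{\iota_L-\iota_L^0}\le1$, and hence
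\[
\E(\iota_L^0-\iota_L)^+\le\E(\iota_L^0-\iota_L)+1=I(\dy XL;\mathcal F_0)+1 .
\]
If $n$ is least with $r_{\max}^n\le2^{-L}$, then $\omega|_n$ confines $\dy XL$ to boundedly many values. So
\[
I(\dy XL;\mathcal F_0)\le I(\omega|_n;\mathcal F_0)+O(1)=H(\omega|_n)-nh+O(1)=o(L).
\]
This proves \eqref{iota}.

Now fix $s\ge0$, and let the stopping time $\kappa$ be the least $k\ge1$ with $|r_{\omega|_k}|\le2^{-s}$. The equality $\kappa(\sigma^{-k}\omega)=k$ implies $r_{\min}2^{-s}\le|r_{\omega_{1-k}}\cdots r_{\omega_0}|\le2^{-s}$. For a given $\omega$ this holds for at most $C$ values of $k$, where $C$ depends only on $\Phi$. Thus, for measurable $\varphi\ge0$,
\begin{equation}\label{stop}
\E[\varphi\circ\sigma^\kappa]=\E\Big[\varphi\cdot\sum_{k\ge1}1_{\{\kappa=k\}}\circ\sigma^{-k}\Big]\le C\,\E\varphi .
\end{equation}

Put $A=\dy{X\circ\sigma^\kappa}L$. Given $\mathcal F_\kappa$, the label $\dy Xs$ has boundedly many possible values, and $\dy X{s+L}$ confines $A$ to boundedly many values. Therefore
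\[
H_E(\dy X{s+L}\mid\dy Xs)\ge H_E(\dy X{s+L}\mid\dy Xs,\mathcal F_\kappa)\ge H_E(A\mid\mathcal F_\kappa)-O(1),
\]
with a constant depending only on $\Phi$. By stationarity on each event $\{\kappa=k\}$, the value of $-\log\PP(A=a\mid\mathcal F_\kappa)$ at $a=A$ is $\iota_L\circ\sigma^\kappa$. Conditioning further on $E$ multiplies these conditional probabilities by at most $1/\PP(E\mid\mathcal F_\kappa)$. Using $x\log x\ge-1$ and \eqref{stop}, we get
\begin{align*}
\PP(E)\,H_E(A\mid\mathcal F_\kappa)&\ge\E[1_E\cdot\iota_L\circ\sigma^\kappa]+\E[1_E\log\PP(E\mid\mathcal F_\kappa)]\\
&\ge\PP(E)\,\alpha L-C\,\E(\alpha L-\iota_L)^+-1 .
\end{align*}
Together with \eqref{iota}, this gives \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
Lemma \ref{info}(iii) shows that $\alpha\chi\le h_\Phi$. Suppose, for a contradiction, that $\alpha<1$ and $c=h_\Phi-\alpha\chi>0$.

We fix the constants first. Let $\varepsilon$ be given by Lemma \ref{sparse} for $\gamma=c/(2C_0)$. Since $\alpha<1$, Lemma \ref{nonsat} provides $L$ such that
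\begin{equation}\label{contra}
H_E(\dy Xs\mid\dy X{s-L})<L-5\quad\text{whenever }s\ge L\text{ and }\PP(E)\ge\varepsilon .
\end{equation}
Let $k$ and $\delta$ be given by Lemma \ref{saturate} for $\varepsilon/2$ and $L$.

Now let $n$ be large. As $\Phi$ has small sumsets, Lemma \ref{sparse} applies to $Y_n$ with $m=C_0n$ and $N=\lceil n\chi\rceil$. By Lemma \ref{info}(iii), there is a translate $Y=Y_n+u$ such that $v_s(Y)\ge\varepsilon$ for at least $\varepsilon cn/3$ integers $s\ge N$. Put
\[
\mathcal I_s=I(\dy Y{s+k};X\mid\dy Ys)+I(\dy Y{s+k};X-Y\mid\dy Ys).
\]
By (E3) these numbers telescope, and so
\[
\sum_{s\ge N}\mathcal I_s\le k\big(I(Y;X\mid\dy YN)+I(Y;X-Y\mid\dy YN)\big)=o(n).
\]
The last step is Lemma \ref{info}(iv), since by (E2) and (E3) the translation by $u$ changes each of its two terms by at most $1$. Hence, for large $n$, there is $s\ge N\ge L$ with $v_s(Y)\ge\varepsilon$ and $\mathcal I_s\le\varepsilon\delta$.

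Consider the events $\{\dy Ys=a\}$. Those on which $4^s\Var(Y\mid\dy Ys=a)\ge\varepsilon/2$ have total probability at least $2\varepsilon$, because this quantity never exceeds $1/4$. By Markov's inequality, those on which the two mutual informations in $\mathcal I_s$ add up to more than $\delta$ have total probability at most $\varepsilon$. So the events for which the conditional law of $(X,Y)$ satisfies the hypotheses of Lemma \ref{saturate} have a union $E$ with $\PP(E)\ge\varepsilon$. That lemma and concavity give $H_E(\dy Xs\mid\dy X{s-L})\ge L-5$, contradicting \eqref{contra}.
\end{proof}

\section{The $L^q$-spectrum and the lower Assouad dimension on the line}\label{Lq}

In this section $\mu$ is the self-similar measure on $\R$ given by $\Phi$ and $(p_i)$. For an invariant measure $\eta$ put $\ell(\eta)=-\int\log p_{\omega_1}\,d\eta$. By (E5), $\ell(\eta)\ge h(\eta)$.

\subsection{A variational inequality}

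The next lemma holds for every $\Phi$. Its proof follows Misiurewicz's proof of the variational principle; see \cite[Chapter 9]{Wa}.

\begin{lemma}\label{variational}
For every $q>1$ there is an ergodic measure $\eta$ such that
\[
\tau(q)\ge(q-1)\dim\pi\eta+q\,\frac{\ell(\eta)-h(\eta)}{\chi(\eta)} .
\]
\end{lemma}

\begin{proof}
For invariant $\eta$ let
\[
F(\eta)=q\ell(\eta)-h(\eta)-(q-1)f(\eta)-\tau(q)\chi(\eta).
\]
By Lemma \ref{info}(i), we must find an ergodic $\eta$ with $F(\eta)\le0$. The functions $h$ and $f$ are affine by (E1), and upper semicontinuous by (E6). Thus $F$ is affine and lower semicontinuous on the compact convex set of invariant measures. By Bauer's principle it attains its minimum at an extreme point, that is, at an ergodic measure. So it suffices to find an invariant $\eta$ with $F(\eta)\le0$.

Let $s\to\infty$ along a sequence realizing the lower limit that defines $\tau(q)$. Let $\mathcal W_s$ be the set of words with $|r_w|\le2^{-s}<|r_{w^-}|$; their lengths are comparable to $s$. For $J\in\mathcal D_s$ let $a_{n,J}$ be the sum of $p_w$ over those $w\in\mathcal W_s\cap\Lambda^n$ with $S_w(0)\in J$. For $w\in\mathcal W_s$ the set $K_w$ lies within $O(2^{-s})$ of $S_w(0)$. Hence $\mu(J)$ is at most the sum of $a_{n,J'}$ over $O(s)$ values of $n$ and boundedly many $J'$ near $J$. By H\"older's inequality there is $n=n(s)$ such that, writing $a_J=a_{n,J}$,
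\[
Z=\sum_Ja_J^q\ge2^{-s\tau(q)-o(s)} .
\]

Choose a random word $v\in\mathcal W_s\cap\Lambda^n$, giving $w$ the probability $a_J^{q-1}p_w/Z$, where $J\in\mathcal D_s$ contains $S_w(0)$. From now on $J$ denotes the random interval containing $S_v(0)$. Given $J$, a word $w$ with $S_w(0)\in J$ has probability $p_w/a_J$. Computing $H(v)$ and $H(v\mid J)$ from these expressions gives
\begin{equation}\label{finite}
-q\,\E\log p_v-H(v)-(q-1)H(v\mid J)=-\log Z\le-\tau(q)\,\E\log|r_v|+o(n).
\end{equation}

Extend $v$ to an infinite sequence $\tilde\omega$ by repeating a fixed letter. After passing to a subsequence, the averages of the laws of $\sigma^j\tilde\omega$, $0\le j<n$, converge weakly to an invariant measure $\eta$. Then $-\frac1n\E\log p_v\to\ell(\eta)$ and $-\frac1n\E\log|r_v|\to\chi(\eta)$. By \eqref{finite}, it remains to show that
\begin{equation}\label{usc}
\limsup\frac{H(v\mid J)}n\le f(\eta)\quad\text{and}\quad\limsup\frac{H(v)}n\le h(\eta).
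\end{equation}

Fix $b\in\N$. For $0\le j<n$ let $B_j=\tilde\omega_{j+1}\dots\tilde\omega_{j+b}$, and let $V_j$ be the image of the left endpoint of $J$ under $S_{\tilde\omega|_j}^{-1}$. As $V_j$ is a function of $J$ and $\tilde\omega|_j$, the chain rule gives
\[
b\,H(v\mid J)-O(b^2)\le\sum_{j<n}H(B_j\mid J,\tilde\omega|_j)\le\sum_{j<n}H(B_j\mid V_j).
\]
The left endpoint of $J$ is within $O(|r_v|)$ of $\pi(\tilde\omega)$, so $|V_j-\pi(\sigma^j\tilde\omega)|=O(r_{\max}^{n-j})$. Hence the average over $j$ of the laws of $(B_j,V_j)$ converges weakly to the law of $(\omega|_b,X)$ under $\eta$. By (E1) and (E6),
\[
\limsup\frac{H(v\mid J)}n\le\frac{H(\omega|_b\mid X)}b .
\]
Letting $b\to\infty$ proves the first part of \eqref{usc}. The same argument with $J$ and $V_j$ omitted proves the second.
\end{proof}

\subsection{The dimension formula}

Let $\mathcal G$ be the semigroup of the maps $S_w$ with $w$ non-empty. For $g\in\mathcal G$ let $r_g$ be its ratio and let $P(g)=\sum_{w:S_w=g}p_w$. Define
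\[
\beta=\inf_{g\in\mathcal G}\frac{\log P(g)}{\log|r_g|},\qquad T(q)=\sup\Big\{t:\sum_{g\in\mathcal G}P(g)^q|r_g|^{-t}<\infty\Big\}.
\]
These numbers depend on the translations only through the exact overlaps. We can now prove our main result.

\begin{theorem}\label{main}
Let $\mu$ be a self-similar measure on $\R$ such that either the $|r_i|$ are integer powers of one number or the $r_i$ are algebraic. More generally, suppose that the IFS has small sumsets. Then:

(i) $\tau(q)=\min\{q-1,T(q)\}$ for every $q>1$;

(ii) $\displaystyle\dimL\mu=\min_{x\in\supp\mu}\dimloc\mu(x)=\dim_\infty\mu=\min\{1,\beta\}$.
\end{theorem}

\begin{proof}
By Lemma \ref{sumsets}, the IFS has small sumsets in all cases.

(i) We begin with the upper bound. Let $\mathcal G_s=\{g\in\mathcal G:2^{-s-1}<|r_g|\le2^{-s}\}$. An infinite sequence has boundedly many prefixes $w$ with $S_w\in\mathcal G_s$. So, for a constant $C$ and each $J\in\mathcal D_s$, the sum of $P(g)$ over those $g\in\mathcal G_s$ with $g(0)\in J$ is at most $C$ times the $\mu$-measure of the $C2^{-s}$-neighbourhood of $J$. Hence
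\[
\sum_{g\in\mathcal G_s}P(g)^q\le C_q\sum_{J\in\mathcal D_s}\mu(J)^q\le2^{-s\tau(q)+o(s)} .
\]
The series defining $T(q)$ therefore converges for every $t<\tau(q)$. Thus $\tau(q)\le\min\{q-1,T(q)\}$.

For the lower bound, take $\eta$ from Lemma \ref{variational}. If $\dim\pi\eta=1$, then $\tau(q)\ge q-1$, since $\ell\ge h$. Otherwise $\dim\pi\eta=h_\Phi/\chi$ by Theorem \ref{ergodic}, and so
\begin{equation}\label{tauchi}
\tau(q)\chi\ge(q-1)h_\Phi+q(\ell-h).
\end{equation}
Let $G_n=S_{\omega|_n}$ and $t<T(q)$. Apply (E5) to $\omega|_n$ conditioned on $G_n$, with $\varphi(w)=p_w$, and to $G_n$, with $\varphi(g)=P(g)^q|r_g|^{-t}$. This gives
\begin{align*}
H(\omega|_n)-H(G_n)&\le n\ell+\E\log P(G_n),\\
H(G_n)&\le-q\,\E\log P(G_n)-tn\chi+O(1).
\end{align*}
Add $q$ times the first inequality to the second, divide by $n$, and let $n\to\infty$. We obtain $t\chi\le(q-1)h_\Phi+q(\ell-h)$. By \eqref{tauchi}, $\tau(q)\ge t$, and hence $\tau(q)\ge T(q)$.

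(ii) We have $P(g)\le|r_g|^\beta$, and $\sum_gP(g)|r_g|^\varepsilon=\sum_wp_w|r_w|^\varepsilon<\infty$ for every $\varepsilon>0$. Thus $T(q)\ge(q-1)\beta$. No word representing $g$ is a proper prefix of another, so $P(g^k)\ge P(g)^k$. The series defining $T(q)$ therefore diverges if $P(g)^q|r_g|^{-t}\ge1$ for some $g$, and so $T(q)\le q\beta$. Now (i) and \eqref{qinfty} give $\dim_\infty\mu=\min\{1,\beta\}$. Theorem \ref{local} supplies the other equalities.
\end{proof}

\begin{corollary}\label{free}
Let $\mu$ be as in Theorem \ref{main} and suppose there are no exact overlaps. Then
\[
\dimL\mu=\min\Big\{1,\ \min_{i\in\Lambda}\frac{\log p_i}{\log|r_i|}\Big\},
\]
and $\tau(q)=\min\{q-1,T(q)\}$ for $q>1$, where $T(q)$ is the solution of $\sum_ip_i^q|r_i|^{-T(q)}=1$.
\end{corollary}

\begin{proof}
Here $P(S_w)=p_w$. So $\log P(S_w)/\log|r_w|$ is a weighted mean of the numbers $\log p_i/\log|r_i|$, and the series defining $T(q)$ is geometric with ratio $\sum_ip_i^q|r_i|^{-t}$.
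\end{proof}

\begin{corollary}\label{BC}
Suppose that $\lambda\in[1/2,1)$ is not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$; for example, let $\lambda$ be transcendental. Let $\mu_\lambda$ be the law of $\sum_{n\ge0}\pm\lambda^n$, with independent fair signs. Then $\dimL\mu_\lambda=\dim_\infty\mu_\lambda=1$, and $\tau(q)=q-1$ for all $q>1$.
\end{corollary}

\begin{proof}
The IFS $\{\lambda x-1,\lambda x+1\}$ is equicontractive and has no exact overlaps. Since $\lambda\ge1/2$, we have $\beta=1/\log(1/\lambda)\ge1$ and $T(q)=(q-1)\beta\ge q-1$.
\end{proof}

\begin{remark}\label{open}
We expect Theorems \ref{ergodic} and \ref{main} to hold for all contraction ratios, but have not proved this. Under exponential separation they follow, for any ratios, from \cite{JR}, \cite[Theorem 6.6]{Sh} and Theorem \ref{local}. The systems left open are therefore those that are not exponentially separated and satisfy neither condition of Lemma \ref{sumsets}.

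Small sumsets were used only to apply Lemma \ref{sparse}. In \cite{OA}, unequal ratios are handled by conditioning on the letter counts of short blocks. In our argument this would make the scales supplied by Lemma \ref{sparse} random. For a general ergodic measure, we do not know how to exclude that each scale is then selected only on an event too rare for Lemma \ref{nonsat} to be of use.
\end{remark}

\begin{thebibliography}{KLV}

\bibitem[Ba]{Ba} S. Baker, \emph{Iterated function systems with super-exponentially close cylinders}, Adv. Math. \textbf{379} (2021), 107548.

\bibitem[BK]{BK} B. B\'ar\'any and A. K\"aenm\"aki, \emph{Super-exponential condensation without exact overlaps}, Adv. Math. \textbf{379} (2021), 107549.

\bibitem[vB]{vB} P. van Beek, \emph{An application of Fourier methods to the problem of sharpening the Berry--Esseen inequality}, Z. Wahrsch. Verw. Gebiete \textbf{23} (1972), 187--196.

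\bibitem[FLR]{FLR} A.-H. Fan, K.-S. Lau and H. Rao, \emph{Relationships between different dimensions of a measure}, Monatsh. Math. \textbf{135} (2002), 191--201.

\bibitem[Fe]{Fe} D.-J. Feng, \emph{Gibbs properties of self-conformal measures and the multifractal formalism}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 787--812.

\bibitem[FH]{FH} D.-J. Feng and H. Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. \textbf{62} (2009), 1435--1500.

\bibitem[HT]{HT} K. E. Hare and S. Troscheit, \emph{Lower Assouad dimension of measures and regularity}, arXiv:1812.05573.

\bibitem[Ho]{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem[JR]{JR} T. Jordan and A. Rapaport, \emph{Dimension of ergodic measures projected onto self-similar sets with overlaps}, Proc. Lond. Math. Soc. \textbf{122} (2021), 191--206.

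\bibitem[KLV]{KLV} A. K\"aenm\"aki, J. Lehrb\"ack and M. Vuorinen, \emph{Dimensions, Whitney covers, and tubular neighborhoods}, Indiana Univ. Math. J. \textbf{62} (2013), 1861--1889.

\bibitem[KK]{KK} S. Kittle and C. Kogler, \emph{The exact overlaps conjecture for self-similar measures on the real line}, arXiv:2610.10511.

\bibitem[LN]{LN} K.-S. Lau and S.-M. Ngai, \emph{Multifractal measures and a weak separation condition}, Adv. Math. \textbf{141} (1999), 45--96.

\bibitem[OA]{OA} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint (2026), result 148 at \texttt{github.com/openai/math}.

\bibitem[PS]{PS} Y. Peres and B. Solomyak, \emph{Existence of $L^q$ dimensions and entropy dimension for self-conformal measures}, Indiana Univ. Math. J. \textbf{49} (2000), 1603--1621.

\bibitem[Ra]{Ra} A. Rapaport, \emph{Proof of the exact overlaps conjecture for systems with algebraic contractions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 1357--1377.

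\bibitem[Sh]{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem[V1]{V1} P. P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. \textbf{32} (2019), 351--397.

\bibitem[V2]{V2} P. P. Varj\'u, \emph{On the dimension of Bernoulli convolutions for all transcendental parameters}, Ann. of Math. \textbf{189} (2019), 1001--1011.

\bibitem[Wa]{Wa} P. Walters, \emph{An Introduction to Ergodic Theory}, Graduate Texts in Mathematics 79, Springer, 1982.

\end{thebibliography}

\end{document}
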